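\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[british]{babel}
\usepackage[hidelinks]{hyperref}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gnp}{\mathbb{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\Rind}{R_{\mathrm{ind}}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\err}{\mathrm{err}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title{An exponential improvement for induced Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

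\begin{document}

\begin{abstract}
Let $\Rind(H;r)$ be the least order of a graph that contains a monochromatic induced copy of $H$ in each of its $r$-edge-colourings. We prove that for every $r\ge2$ there is $\delta>0$ such that
\[\Rind(H;r)\le e^{-\delta k}r^{rk}\]
whenever $H$ has $k$ vertices and $k$ is large. In particular, $\Rind(H;2)\le(4-\varepsilon)^k$. This improves the bound $r^{Crk}$ of Arag\~ao, Campos, Dahia, Filipe and Marciano, and is exponentially smaller than the Erd\H{o}s--Szekeres bound for cliques. We also prove, for all $r$ and $k$, that $\Rind(H;r)$ is at most an absolute power of the ordinary Ramsey number $R(K_k;r)$.
\end{abstract}

\maketitle

\section{Introduction}

For a graph $H$ and an integer $r\ge2$, let $R(H;r)$ be the least $N$ such that $K_N$ contains a monochromatic copy of $H$ however its edges are coloured with $r$ colours. The classical arguments of Erd\H{o}s~\cite{Erd47} and of Erd\H{o}s and Szekeres~\cite{ES} give
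\begin{equation}\label{eq:classical}
2^{k/2}\le R(K_k;r)\le r^{rk}.
\end{equation}
The base of the upper bound was first lowered by Campos, Griffiths, Morris and Sahasrabudhe~\cite{CGMS}, who proved that $R(K_k;2)\le(4-\varepsilon)^k$ for large $k$. Gupta, Ndiaye, Norin and Wei~\cite{GNNW} then reached $3.8^k$, and Balister et al.~\cite{Book} obtained $R(K_k;r)\le e^{-\delta k}r^{rk}$ for each fixed $r$.

Say that $G$ is \emph{induced $r$-Ramsey} for $H$ if every $r$-colouring of its edges has a monochromatic copy of $H$ that is induced in $G$. Such graphs always exist~\cite{Deu,EHP,Rod}, and the \emph{induced Ramsey number} $\Rind(H;r)$ is the least order of one. Note that $\Rind(K_k;r)=R(K_k;r)$. Erd\H{o}s conjectured that $\Rind(H;2)$ is at most exponential in $k=v(H)$. After the bounds $k^{O(k\log k)}$ of Kohayakawa, Pr\"omel and R\"odl~\cite{KPR} and $k^{O(k)}$ of Conlon, Fox and Sudakov~\cite{CFS}, the conjecture was proved by Arag\~ao, Campos, Dahia, Filipe and Marciano~\cite{ACDFM}, who showed that
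\begin{equation}\label{eq:ACDFM}
\Rind(H;r)\le r^{Crk}
\end{equation}
for a large absolute constant $C$. The off-diagonal problem has since been studied in~\cite{ACFK,ZKM}, and Nenadov~\cite{Nen} found the correct order of the exponent for two colours throughout the off-diagonal range (see also Yang~\cite{Yang}). On the diagonal, these results again give $2^{O(k)}$.

Our main result is that the base can be taken to be smaller than that in~\eqref{eq:classical}.

\begin{thm}\label{thm:two}
There exists $\varepsilon>0$ such that, for all sufficiently large $k$,
\[\Rind(H;2)\le(4-\varepsilon)^k\]
for every graph $H$ with $k$ vertices.
\end{thm}

The proof works for any fixed number of colours, and almost every graph of the right order serves as a host.

\begin{thm}\label{thm:multi}
For each $r\ge2$ there exists $\delta>0$ such that the following holds for $N=\lfloor e^{-\delta k}r^{rk}\rfloor$. With probability tending to $1$ as $k\to\infty$, the random graph $\Gnp(N,1/2)$ is induced $r$-Ramsey for every graph with $k$ vertices.
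\end{thm}

Theorem~\ref{thm:multi} contains Theorem~\ref{thm:two}, and extends the bound of~\cite{Book} from cliques to all graphs. Our second result allows $r$ to grow, and compares the induced and ordinary Ramsey numbers of the same graph. Write $\rho(H)$ for the maximum of $e(H')/v(H')$ over the subgraphs $H'$ of $H$.

\begin{thm}\label{thm:poly}
There is an absolute constant $C$ such that
\[\Rind(H;r)\le(k/\rho)^{\rho}\,R(H;r)^C\]
for every $r\ge2$ and every graph $H$ with $k$ vertices and $\rho=\rho(H)>0$. Consequently, for all $k,r\ge2$,
\begin{equation}\label{eq:poly}
R(K_k;r)\le\max_{v(H)=k}\Rind(H;r)\le R(K_k;r)^{C+2}.
\end{equation}
\end{thm}

Thus~\eqref{eq:poly} is optimal up to a constant factor in the exponent for every $r$ and $k$, whatever the true growth of $R(K_k;r)$ may be, and it implies~\eqref{eq:ACDFM}. A comparison of this kind, with an exponent that grows with $H$, was proved by Conlon, Dellamonica, La Fleur, R\"odl and Schacht~\cite{CDLRS}. If $H$ has maximum degree $\Delta$, then $\rho\le\Delta/2$, and Dragani\'c and Sudakov~\cite{DS} proved that $R(H;r)\le r^{8r\Delta}k$. Theorem~\ref{thm:poly} therefore gives
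\[\Rind(H;r)\le r^{O(r\Delta)}k^{\Delta/2+C},\]
which for large $\Delta$ improves the exponent $2\Delta+8$ of Conlon, Fox and Zhao~\cite{CFZ}.

We do not know whether the exponent in~\eqref{eq:poly} can be replaced by $1+o(1)$. In particular, our $\varepsilon$ is very small, and we do not reach the base $3.8$ known for cliques.

\subsection{An overview of our approach}

From~\cite{ACDFM} we take the random host, and the idea of an Erd\H{o}s--Szekeres induction that carries a well-distributed family of copies, with failure probabilities small enough for union bounds over vertex sets. The induction in~\cite{ACDFM} loses a large constant factor with each new vertex. We add about $\sqrt k$ vertices at a time, and lose only a factor polynomial in $k$ in doing so. This already gives the bound $r^{rk+o(k)}$.

To go further we follow the case division of~\cite{Book}. If there is no large set in which the colours are evenly distributed, then the first linearly many steps each gain a constant factor. If there is such a set, then inside it we find a book whose spine is a monochromatic induced copy of a linear-sized part of $H$, and apply the induction to its pages.

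\subsection{Resampling}

Each of these steps is carried out in a colouring of the complete graph, and is then transferred to the random graph. This is the philosophy of the dense model theorems of Conlon and Gowers~\cite{CG}. Our mechanism is an entropy argument, and uses no containers.

Suppose that a random graph is not too unlikely to have a bad colouring. Reveal the colours of the pairs meeting a small random set of vertices. On a much smaller random set, the remaining pairs are then almost independent, and most of them are still edges with about the right probability. So we may \emph{resample} these pairs, by tossing fresh coins for the edges and reading their colours from a colouring of the complete graph, at the cost of a small proportion of errors. Conditioning on a random sample to remove correlations is known as pinning~\cite{Mon,RT}; a related use of conditioning appears in~\cite{KS}. The coupling that we use is in the style of Marton~\cite{Mar}.

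The difficulty is that the copies found by the Erd\H{o}s--Szekeres algorithm may all rely on a tiny set of pairs, which the errors could destroy. We therefore resample only pairs that meet the newly added vertices, and arrange for these to be evenly used. The rest of each copy is found by induction in the true colouring. The large factor needed for sampling is paid only once, since the induction hypothesis is itself a statement about spread measures.

\section{Reduction to a key lemma}\label{sec:reduction}

In this section we state the key lemma, from which all of our results will follow, and reduce Theorem~\ref{thm:multi} to two propositions. Logarithms are natural unless a base is shown.

\subsection{Preliminaries}

A \emph{colouring} of a finite set $W$ is a map $c:\binom W2\to\{0,1,\dots,r\}$, where $0$ stands for a non-edge. Its \emph{graph} consists of the pairs $e$ with $c(e)\ne0$, and it is \emph{complete} if it never takes the value $0$. A colouring of a graph $G$ is a colouring of $V(G)$ whose graph is $G$.

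A \emph{pattern} in $W$ is a colouring $P$ of a set $V(P)\subset W$. It \emph{appears} in $c$ if it is a restriction of $c$. It is a \emph{copy of $H$ in colour $i$} if its graph is isomorphic to $H$ and its only values are $0$ and $i$. Thus a copy that appears in a colouring of $G$ is induced in $G$.

Let $e_i^c(Z,Z')$ count the ordered pairs $(u,v)\in Z\times Z'$ with $u\ne v$ and $c(uv)=i$, and write $d_i^c(x,U)=e_i^c(\{x\},U)$. In the next three definitions, $m=|W|$ and $0<p<1$ is the edge probability of the host graph.

\begin{defi}
A complete colouring $\chi$ of $W$ is a \emph{$B$-model} of a colouring $c$ if
\[\big|e_i^c(Z,Z')-p\,e_i^\chi(Z,Z')\big|\le m^2/B\]
for all $Z,Z'\subset W$ and $i\in[r]$.
\end{defi}

\begin{defi}
A probability measure $\mu$ on patterns in $W$ is \emph{$(n,A)$-spread on $W$} if, for every non-empty $L\subset W$,
\[\mu\big(\{P:L\subset V(P)\}\big)\le\frac Am\Big(\frac nm\Big)^{|L|-1}.\]
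\end{defi}

A \emph{split pattern} is a pattern $P$ with a partition of $V(P)$ into a \emph{spine} $S(P)$ and a set $K(P)$ of \emph{pages}, either of which may be empty. Some pairs of $V(P)$ are declared \emph{free}, according to one of two rules. In \emph{type I} the free pairs are those meeting the spine. In \emph{type II} they are those joining the spine to the pages.

For $L\subset V(P)$, set $\omega_P(L)=p^{-x}(1-p)^{-y}$, where $x$ and $y$ count the free pairs inside $L$ that are edges and non-edges of $P$, respectively. For a probability measure $\mu$ on split patterns, set
\[\mu_P(L)=\mu\big(\{P':L\cap S(P)\subset S(P')\text{ and }L\cap K(P)\subset K(P')\}\big).\]

\begin{defi}\label{def:plan}
A probability measure $\mu$ on split patterns in $W$ is an \emph{$(n,A,B)$-plan} for $(c,\chi)$ if every $P$ in its support has the following properties.
\begin{enumerate}[(P1)]
\item $P(e)\in\{0,\chi(e)\}$ for every free pair $e$, and $P(e)=c(e)$ for every other pair of $V(P)$.
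\item $\omega_P(L)\mu_P(L)\le(A/m)(n/m)^{|L|-1}$ for every non-empty $L\subset V(P)$.
\item $\omega_P(L)\mu_P(L)\le(B/m^2)(n/m)^{|L|-2}$ for every $L\subset V(P)$ that contains a free pair.
\end{enumerate}
\end{defi}

Note that if $B\le An$, then the inequality in (P3) implies that in (P2).

\subsection{The key lemma}

The lemma says that plans can be realised. We write $\Gnp(W,p)$ for the binomial random graph on $W$.

\begin{lem}\label{lem:key}
Let $k\ge1$, $r\ge2$ and $0<p<1$, fix one of the two types, and set $D=2^{15}k^2$. Let $1\le A\le n$ and $B\ge Dr$, and let $W$ be a set of size $m\ge B^{22}n$. Let $\cT$ be a family of patterns in $W$, each with between $1$ and $k$ vertices. Let $\cB$ be a family of colourings of $W$ such that, for every $c\in\cB$,
\begin{enumerate}[\normalfont(a)]
\item no $(Dn,DA)$-spread measure on $W$ is supported on members of $\cT$ that appear in $c$;
\item for each $B$-model $\chi$ of $c$, some $(n,A,B)$-plan for $(c,\chi)$ is supported on splittings of members of $\cT$.
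\end{enumerate}
Then $\Gnp(W,p)$ has a colouring in $\cB$ with probability at most $\exp(-m^2/B^{11})$.
\end{lem}

In the proof of Theorem~\ref{thm:multi} we fix $r$, take $\xi>0$ sufficiently small in terms of $r$, and let $k\to\infty$. Set
\begin{equation}\label{eq:params}
N=\big\lfloor e^{-\xi^4k}r^{rk}\big\rfloor,\qquad N_1=r^{rk}\exp\Big(-\frac{\xi^{8/5}k}{10r}\Big),\qquad t=\lfloor\xi^{4/5}k\rfloor,\qquad Q=\exp(k^{2/3}).
\end{equation}
Let $G\sim\Gnp(N,1/2)$, and let $H$ be a graph with vertex set $[k]$. An event holds \emph{with very high probability} if it fails with probability $o(2^{-k^2})$, uniformly in $H$.

\begin{defi}
A set $U$ is \emph{balanced} in $c$ if at least half of the vertices $x\in U$ satisfy $d_i^c(x,U)\ge(1/r-\xi)|U|/2$ for every $i\in[r]$.
\end{defi}

\begin{prop}\label{prop:unbalanced}
With very high probability, a monochromatic copy of $H$ appears in every colouring of $G$ that has no balanced set of size at least $N_1$.
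\end{prop}

\begin{prop}\label{prop:balanced}
With very high probability, a monochromatic copy of $H$ appears in every colouring of $G$ that has a balanced set of size at least $N_1$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Set $\delta=\xi^4$, apply both propositions, and take a union bound over the at most $2^{k^2}$ choices of $H$.
\end{proof}

We will use models only through their degrees.

\begin{obs}\label{obs:degrees}
Let $p=1/2$, let $\chi$ be a $B$-model of $c$, and let $\emptyset\ne U\subset W$. All but at most $8rm^2/(\xi B|U|)$ vertices $x\in U$ satisfy $|d_i^\chi(x,U)-2d_i^c(x,U)|\le\xi|U|/2$ for every $i\in[r]$.
\end{obs}

\begin{proof}
The set $Z$ of vertices that fail for a given colour and sign satisfies $|Z|\cdot\xi|U|/2\le2m^2/B$.
\end{proof}

\subsection{Structure of the paper}

Section~\ref{sec:warmup} contains the simplest application of Lemma~\ref{lem:key}, which proves Theorem~\ref{thm:poly}. In Section~\ref{sec:ES} we carry out the Erd\H{o}s--Szekeres induction and prove Proposition~\ref{prop:unbalanced}. In Section~\ref{sec:books} we use both of these sections to prove Proposition~\ref{prop:balanced}. Lemma~\ref{lem:key} is proved in Section~\ref{sec:key}, and the appendix derives the form of the book theorem of~\cite{Book} that we need.

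\section{Warm-up: comparison with ordinary Ramsey numbers}\label{sec:warmup}

Here every pair is resampled. For use in Section~\ref{sec:books}, we allow the set of acceptable copies to be restricted.

\begin{lem}\label{lem:blackbox}
Let $H$ be a graph with $k$ vertices, let $0<p\le1/2$, and let $R\ge k$ be an integer. Set
\[\Theta=p^{-\rho(H)-1}(1-p)^{-(k+1)/2}\qquad\text{and}\qquad B=2^{16}k^2rR^2/p.\]
Let $|W|=m\ge B^{22}\Theta R$, and let $\cT$ be a family of monochromatic copies of $H$ in $W$. Suppose that, for every complete colouring $\chi$ of $W$, every $R$-subset of $W$ contains a member of $\cT$ that agrees with $\chi$ on all of its edges. Then, with probability at least $1-\exp(-m^2/B^{11})$, some member of $\cT$ appears in every colouring of $\Gnp(W,p)$.
\end{lem}

\begin{proof}
We apply Lemma~\ref{lem:key} in type I, with $A=n=\Theta R$, to the family $\cB$ of colourings in which no member of $\cT$ appears. Condition (a) is trivial. Given $\chi$, choose a uniformly random $R$-set, take a member $P$ of $\cT$ inside it as in the hypothesis, and let all of $V(P)$ be the spine. The law $\mu$ of $P$ satisfies (P1), and $\mu_P(L)\le(R/m)^{|L|}$.

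Write $\rho=\rho(H)$. A set $L\subset V(P)$ of size $j\ge2$ spans at most
\[\min\Big\{\binom j2,\rho j\Big\}\le1+(j-2)(\rho+1)\]
edges; use the first term if $j\le2\rho+1$, and the second otherwise. It spans at most $\binom j2\le1+(j-2)(k+1)/2$ non-edges. Hence $\omega_P(L)\le(2/p)\Theta^{j-2}$, which gives (P3). Since $\Theta\ge1/p\ge2$, we also have $\omega_P(L)\le\Theta^{|L|}$ for every $L$, which gives (P2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
If $H$ has at most one edge, then $\Rind(H;r)=R(H;r)=k$, so assume that it has at least two. Let $R=R(H;r)$. Then $R\ge k\ge3$, and $r<\binom R2$, since otherwise $K_R$ has a rainbow colouring. Moreover $R\ge2^{\rho-1}$. Indeed, if $H'$ attains $\rho$, then a random $2$-colouring of $K_R$ has on average at most $R^{v(H')}2^{1-e(H')}$ monochromatic copies of $H'$, and this must be at least $1$.

Apply Lemma~\ref{lem:blackbox} with $p=\rho/k\in[1/(2k),1/2]$, and with $\cT$ the family of all monochromatic copies of $H$. As $(1-p)^{-1}\le4^p$, we have
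\[\Theta\le2k\,(k/\rho)^\rho\,2^{\rho+1}\le(k/\rho)^\rho R^{O(1)}\qquad\text{and}\qquad B\le R^{O(1)}.\]
This proves the first assertion. The second follows because $(k/\rho)^\rho\le e^{k/e}\le R(K_k;r)^2$, by~\eqref{eq:classical}.
\end{proof}

\section{Erd\H{o}s--Szekeres steps}\label{sec:ES}

In this section and the next, $p=1/2$ and the parameters are as in~\eqref{eq:params}. Let $H_a$ be the subgraph of $H$ induced by $[a]$. For $\ba\in[k]^r$, write $|\ba|=\sum_ia_i$, and call a pattern an \emph{$\ba$-copy} if it is a copy of $H_{a_i}$ in colour $i$ for some $i\in[r]$. We will find $\ba$-copies in sets of size $2^{f(\ba)+o(k)}$, for functions $f$ of the following kind.

\begin{defi}\label{def:admissible}
A function $f:\ZZ^r\to\mathbb R$ is \emph{weakly admissible} if for each $\ba\in[k]^r$ there are $\lambda\in[0,2r]^r$ and $\beta\in[0,1]$ such that
\begin{equation}\label{eq:admissible}
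f(\ba)\ge\beta\max_ia_i,\qquad f(\ba-\bb)\le f(\ba)-\lambda\cdot\bb\quad\text{for all }\bb\in\ZZ_{\ge0}^r,
\end{equation}
and one of the following holds:
\begin{enumerate}[(A)]
\item $\sum_i2^{1-\beta-\lambda_i}\le1$;
\item $\beta=1$, $2^{f(\ba)}\ge N_1$, and $\lambda_i=\log_2r-\xi^2/50$ for every $i$.
\end{enumerate}
It is \emph{admissible} if (A) can be chosen for every $\ba$.
\end{defi}

When $\beta=1$, condition (A) is the usual Erd\H{o}s--Szekeres recursion. The term $1-\beta$ is the price of working in a set with fewer than $2^{a_i}$ vertices, where a typical copy of $H_{a_i-1}$ has no extension. If $f$ is a minimum of affine functions, then the second part of~\eqref{eq:admissible} holds with $\lambda$ the gradient of any one that attains the minimum at $\ba$.

Set $s=\lceil\sqrt k\rceil$, and define
\[n(\ba)=Q\,k^{3\lceil|\ba|/s\rceil}\,2^{f(\ba)}\qquad\text{and}\qquad A(\ba)=Q^{1/2}k^{3\lceil|\ba|/s\rceil}.\]
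Note that $2^s$ and $k^{3\lceil|\ba|/s\rceil}$ are both $Q^{o(1)}$.

\begin{lem}\label{lem:ES}
Let $f$ be admissible. With very high probability, the following holds for every colouring $c$ of $G$, every $\ba\in[k]^r$ and every $W\subset V(G)$ with $|W|\ge Q^{22}n(\ba)$. Some $(n(\ba),A(\ba))$-spread measure on $W$ is supported on $\ba$-copies that appear in $c$.

If $f$ is only weakly admissible, then the same holds for the colourings that have no balanced set of size at least $N_1$.
\end{lem}

\begin{proof}
Fix $\ba$ and $W$ with $m=|W|\ge Q^{22}n(\ba)$. Let $\cB$ consist of the colourings of $W$ for which the conclusion fails for $(\ba,W)$, but holds for all $(\ba',U)$ with $|\ba'|<|\ba|$ and $U\subset W$. In the weakly admissible case, we also require that there is no balanced set of size at least $N_1$. We will apply Lemma~\ref{lem:key} in type I, with $\cT$ the family of $\ba$-copies, and with
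\[n=n(\ba)/D,\qquad A=A(\ba)/D,\qquad B=Q.\]
This suffices: a counterexample to the lemma with $|\ba|$ minimal yields a member of one of the families $\cB$, and
\[\sum_{m\ge Q^{22}}k^rN^m\exp(-m^2/Q^{11})=o(2^{-k^2}).\]
Condition (a) holds by definition. So fix $c\in\cB$ and a $B$-model $\chi$ of $c$, and let $\lambda$ and $\beta$ be as in Definition~\ref{def:admissible}. Our task is to construct a plan.

Build a random $r$-ary tree of depth $s$, whose nodes are subsets of $W$ called \emph{cells}. The root is $W$. In each non-empty cell $U$ at depth less than $s$, choose a uniformly random \emph{pivot} $x\in U$, and let the $i$th child of $U$ be $\{y\in U\setminus\{x\}:\chi(xy)=i\}$. An empty cell has $r$ empty children. Each leaf has a vector $\bb$ with $|\bb|=s$, which counts the steps of each colour on the path to it. Call the leaf $U$ \emph{large} if
\begin{equation}\label{eq:large}
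|U|\ge\tfrac1{16}\,2^{(1-\beta)s-\lambda\cdot\bb}\,m.
\end{equation}

\begin{claim}\label{claim:cover}
The expected number of vertices in large leaves is at least $m/2$.
\end{claim}

\begin{proof}
The leaves partition $W$, apart from at most $r^s=o(m)$ pivots. In case (A), the right-hand sides of~\eqref{eq:large} sum to $\frac m{16}\big(\sum_i2^{1-\beta-\lambda_i}\big)^s\le m/16$, and we are done.

In case (B), call a cell \emph{tiny} if it has fewer than $r^{-s}m/16$ vertices. The tiny cells with no tiny proper ancestor number at most $r^s$, so tiny cells cover at most $m/16$ vertices.

A cell $U$ that is not tiny has at least $N_1$ vertices, and so is not balanced. By Observation~\ref{obs:degrees}, at least a third of the vertices $x\in U$ have $d_i^\chi(x,U)\le(1/r-\xi/2)|U|$ for some $i$. If the children of $U$ have sizes $q_1|U|,\dots,q_r|U|$, then
\[\sum_i\sqrt{q_i/r}\le1-\frac12\sum_i\big(\sqrt{q_i}-\sqrt{1/r}\big)^2.\]
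This is always at most $1$, and it is at most $1-\xi^2/32$ if the pivot is one of the vertices above. Hence the sum $Z$ of $\sqrt{|U|}$ over the leaves with no tiny proper ancestor satisfies
\[\EE Z\le(1-\xi^2/96)^s\,r^{s/2}\sqrt m.\]
The threshold in~\eqref{eq:large} is now $\tau=2^{\xi^2s/50}r^{-s}m/16$. Those of these leaves that are not large cover at most $\sqrt\tau Z$ vertices, and $\sqrt\tau\,\EE Z\le m/4$. The claim follows.
\end{proof}

Choose $y\in W$ uniformly at random, independently of the tree, and condition on the event that $y$ lies in a large leaf $U$. By the claim, this multiplies probabilities by at most $2$. Let $\bb$ be the vector of $U$.

Suppose first that $\ba-\bb\in[k]^r$. By~\eqref{eq:admissible} and~\eqref{eq:large}, and since $k^3\ge32D$,
\begin{equation}\label{eq:slack}
\frac{n(\ba-\bb)}{|U|}\le\frac n{2m}\,2^{-(1-\beta)s}\qquad\text{and}\qquad A(\ba-\bb)\le\frac A2.
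\end{equation}
In particular $|U|\ge Q^{22}n(\ba-\bb)$, so the definition of $\cB$ supplies an $(n(\ba-\bb),A(\ba-\bb))$-spread measure on $U$. Draw from it a copy of $H_{a_i-b_i}$ in some colour $i$ that appears in $c$, and let $K$ be its vertex set. If instead $b_i\ge a_i$ for some $i$, then fix such an $i$ and let $K=\emptyset$.

In both cases, let $S$ consist of the first $\min\{a_i,b_i\}$ pivots at which the path to $U$ takes a step of colour $i$. Then $\chi$ has colour $i$ on all pairs of $S\cup K$ that meet $S$. We may therefore extend $c|_K$ to a copy $P$ of $H_{a_i}$ in colour $i$, with spine $S$ and pages $K$, that satisfies (P1). Let $\mu$ be the law of $P$.

Let $L\subset V(P)$ have $j$ spine vertices and $\ell$ pages, and set $\zeta=16s\,2^{2rs}=Q^{o(1)}$. Every ancestor of a large leaf has at least $sm/\zeta$ vertices. So, for any fixed $y_0\in W$, the probability that $y_0$ lies in a large leaf and that $j$ given vertices are all pivots on its path is at most $(\zeta/m)^j$. Thus
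\begin{equation}\label{eq:nopages}
\mu_P(L)\le2(\zeta/m)^j\qquad\text{if }\ell=0.
\end{equation}
If $\ell\ge1$, take $y_0$ to be a page in $L$. Given the tree, $y$ falls in the leaf $U$ containing $y_0$ with probability $|U|/m$. By spreadness and~\eqref{eq:slack},
\begin{equation}\label{eq:pages}
\mu_P(L)\le\frac Am\Big(\frac\zeta m\Big)^j\Big(\frac n{2m}\,2^{-(1-\beta)s}\Big)^{\ell-1}\qquad\text{if }\ell\ge1.
\end{equation}

The sets with no free pair have $j=0$ or $(j,\ell)=(1,0)$. For them (P2) follows at once, since $2\zeta\le A$. As $B\le An$, it remains to check (P3). For $j\ge1$ we have
\[\omega_P(L)=2^{\binom j2+j\ell}\le2^\ell\big(2^{s+\ell}\big)^{j-1}.\]
If $\ell=0$ and $j\ge2$, then (P3) follows from~\eqref{eq:nopages}, because $\zeta2^s=Q^{o(1)}$. Now let $j,\ell\ge1$. By~\eqref{eq:admissible} we have $n\ge Q2^{\beta\ell}/D$, and hence $\zeta2^{s+\ell}\le n\,2^{(1-\beta)(\ell-1)}$. Since $j\le s$, it follows from~\eqref{eq:pages} that
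\[\omega_P(L)\mu_P(L)\le2^\ell\,\frac{A\zeta}{m^2}\Big(\frac nm\,2^{(1-\beta)(\ell-1)}\Big)^{j-1}\Big(\frac n{2m}\,2^{-(1-\beta)s}\Big)^{\ell-1}\le\frac{2A\zeta}{m^2}\Big(\frac nm\Big)^{j+\ell-2}.\]
As $2A\zeta=Q^{1/2+o(1)}\le B$, the measure $\mu$ is a plan.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unbalanced}]
Let $M=\log_rN_1$, and define
\[f(\ba)=\min\Big\{|\ba|\log_2r,\ |\ba|\log_2r-\frac{\xi^2}{50}\big(|\ba|-M\big)\Big\}.\]
If $|\ba|\le M$, then~\eqref{eq:admissible} and (A) hold with $\beta=1$. If $|\ba|>M$, then $f(\ba)\ge\log_2N_1\ge k$, so~\eqref{eq:admissible} and (B) hold. Thus $f$ is weakly admissible. For $\ba=(k,\dots,k)$ we have $|\ba|-M=\xi^{8/5}k/(10r\log r)$, and therefore
\[Q^{22}n(\ba)\le e^{-2\xi^4k+o(k)}r^{rk}\le N.\]
Now apply Lemma~\ref{lem:ES} with $W=V(G)$.
\end{proof}

We will also need the gain that comes from starting away from the diagonal. Let $\ba^{(i)}$ have $i$th coordinate $k-t$ and all other coordinates $k$, and set
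\[n'=Q^2\,r^{rk-t}e^{-t^2/(4rk)}.\]

\begin{lem}\label{lem:offdiagonal}
With very high probability, the following holds for every colouring $c$ of $G$, every $i\in[r]$ and every $U\subset V(G)$ with $|U|\ge Q^{22}n'$. Some $(n',Q^{2/3})$-spread measure on $U$ is supported on $\ba^{(i)}$-copies that appear in $c$.
\end{lem}

\begin{proof}
By symmetry, let $i=1$. Set $x=\ba^{(1)}/(rk-t)$ and $\lambda_j=\log_2(1/x_j)$, and let $f_1(\ba)=\lambda\cdot\ba$. The probability vector $x$ has total variation distance at least $t/(2rk)$ from the uniform one, so Pinsker's inequality gives
\[2^{f_1(\ba^{(1)})}\le r^{rk-t}e^{-t^2/(4rk)}.\]
By Lemma~\ref{lem:ES}, it is enough to find an admissible $f\le f_1$. If $r\ge3$, then every $\lambda_j\ge1$, so $f_1$ itself is admissible, with $\beta=1$.

If $r=2$, then $\lambda_1\ge1$ and $\lambda_2\ge0.95$. Let $f_2(\ba)=\frac94a_1+\frac34a_2$ and $f=\min\{f_1,f_2\}$. Where $f=f_2$, we may take $\beta=3/4$, since $2^{-2}+2^{-1/2}\le1$. Where $f=f_1$, we have $0.2\,a_2\le1.25\,a_1$. Hence $f(\ba)\ge a_1+0.95\,a_2\ge\max\{a_1,a_2\}$, and we may take $\beta=1$.
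\end{proof}

\section{Books in balanced sets}\label{sec:books}

We use the following form of the book theorem of Balister et al.~\cite[Theorem 2.1]{Book}. Their statement does not record where the spine and the pages lie, so we repeat their short deduction in Appendix~\ref{app:book}.

\begin{lem}\label{lem:book}
For each $r\ge2$ there is $C_1\ge1$ such that the following holds when $\xi$ is sufficiently small and $t$ is sufficiently large in terms of $\xi$. Let $\chi$ be a complete colouring of a set $X$ with $|X|\ge\exp(C_1\xi^{-3/4}t)$, and let $Y$ be a non-empty finite set. For $x\in X$ and $i\in[r]$, let $N_i(x)\subset Y$ have size at least $(1/r-5\xi)|Y|$. Then there are $i\in[r]$ and a $t$-set $S\subset X$, all of whose pairs have colour $i$, such that
\[\Big|\bigcap_{x\in S}N_i(x)\Big|\ge\eta|Y|,\qquad\text{where }\eta=e^{-C_1\xi t}r^{-t}.\]
\end{lem}

We first make the spine induced. Let $H^*$ be the subgraph of $H$ induced by its last $t$ vertices, and set $R=\lceil\exp(C_1\xi^{-3/4}t)\rceil$ and $m_1=R^{70}$. Since $\xi$ is small and $\xi^{-3/4}t\le\xi^{1/20}k$, we have $R\ge\eta^{-3}$ and $m_1\le2^{k/4}$.

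\begin{lem}\label{lem:inducedbook}
With very high probability, the following holds for every colouring $c$ of $G$ and every $X\subset V(G)$ of size $m_1$. Let $Y$ be a non-empty finite set, and for $x\in X$ and $i\in[r]$ let $N_i(x)\subset Y$ have size at least $(1/r-4\xi)|Y|$. Then there are $i\in[r]$ and $S\subset X$ such that $c|_S$ is a copy of $H^*$ in colour $i$, and $|\bigcap_{x\in S}N_i(x)|\ge\eta|Y|/2$.
\end{lem}

\begin{proof}
We first prove the statement for $Y=[R]$, with $5\xi$ in place of $4\xi$ and $\eta$ in place of $\eta/2$. Fix $X$ and the sets $N_i(x)$. Let $\cT$ consist, for each $i$, of all copies of $H^*$ in colour $i$ on sets $S\subset X$ with $|\bigcap_{x\in S}N_i(x)|\ge\eta R$. By Lemma~\ref{lem:book}, we may apply Lemma~\ref{lem:blackbox} to $H^*$ and $\cT$, with $p=1/2$, $\Theta\le2^{t+1}\le R$ and $B\le R^3$. The failure probability is at most $\exp(-m_1R^{37})$. This allows a union bound over the at most $N^{m_1}2^{rm_1R}$ choices of $X$ and the sets $N_i(x)$.

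For general $Y$, sample $R$ elements of $Y$ independently and uniformly. There are $e^{O(t^2)}$ sets of the form $\bigcap_{x\in S}N_i(x)$ with $1\le|S|\le t$. By Hoeffding's inequality, the density of any one of them in the sample differs from its density in $Y$ by more than $\eta/2$ with probability at most $2\exp(-R^{1/3}/2)$. So some sample is accurate for all of them, and we apply the first case to that sample.
\end{proof}

We now resample only the pairs between the spine and the pages. To use these pairs evenly, we pack many books with spines in a small random set.

\begin{proof}[Proof of Proposition~\ref{prop:balanced}]
Fix $W\subset V(G)$ with $m=|W|\ge N_1$. Let $\cB$ consist of the colourings of $W$ in which $W$ is balanced, no monochromatic copy of $H$ appears, and the conclusions of Lemmas~\ref{lem:offdiagonal} and~\ref{lem:inducedbook} hold for subsets of $W$. We will apply Lemma~\ref{lem:key} in type II, with $\cT$ the family of monochromatic copies of $H$, and with
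\[A=n=m/Q^{22}\qquad\text{and}\qquad B=Q.\]
This suffices, by those two lemmas and since $2^N\exp(-N_1^2/Q^{11})=o(2^{-k^2})$. Condition (a) is trivial, so fix $c\in\cB$ and a $B$-model $\chi$ of $c$.

Set $u=\lceil\eta m/4\rceil$. Since $C_1\xi t\le\xi^{8/5}k/(10r)$ and $t^2/(4rk)=(1-o(1))\,\xi^{8/5}k/(4r)$, we have
\begin{equation}\label{eq:gain}
\frac{n'}u\le4Q^2\exp\Big(-\frac{t^2}{4rk}+C_1\xi t+\frac{\xi^{8/5}k}{10r}\Big)\le\frac1{2Q^{22}}=\frac n{2m}.
\end{equation}

By Observation~\ref{obs:degrees}, at least $m/3$ vertices $x\in W$ have $d_i^\chi(x,W)\ge(1/r-2\xi)m$ for every $i$. Let $X'$ be a uniformly random set of $2m_1$ of these vertices, and let $Y=W\setminus X'$. A \emph{book} is a triple $(i,S,U)$ such that $S\subset X'$ spans a copy of $H^*$ in colour $i$ in $c$, the set $U\subset Y$ has size $u$, and $\chi$ has colour $i$ on all of $S\times U$. Take a maximal family of books whose sets $S\times U$ are pairwise disjoint.

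We claim that this family covers at least $\xi mm_1$ pairs. If not, then some $m_1$ vertices $x\in X'$ each lie in at most $\xi m$ covered pairs. For these vertices, let $N_i(x)$ be the set of $y\in Y$ such that $\chi(xy)=i$ and $(x,y)$ is not covered. Then $|N_i(x)|\ge(1/r-4\xi)|Y|$, so Lemma~\ref{lem:inducedbook} gives a further book, a contradiction. The family therefore has at least $\xi mm_1/(tu)$ members.

Choose one of them, $(i,S,U)$, uniformly at random. By~\eqref{eq:gain}, Lemma~\ref{lem:offdiagonal} applies to $U$. No monochromatic copy of $H$ appears in $c$, so the resulting measure is supported on copies of $H_{k-t}$ in colour $i$. Draw one, with vertex set $K$. Assigning the values $0$ and $i$ to the pairs between $S$ and $K$ as $H$ dictates, we obtain a copy $P$ of $H$ with spine $S$ and pages $K$ that satisfies (P1). Let $\mu$ be its law.

Let $L\subset V(P)$ have $j$ spine vertices and $\ell$ pages. Any $j$ given vertices lie in $X'$ with probability at most $(6m_1/m)^j$. Also $6m_12^k\le n$, since $m_1\le2^{k/4}$ and $n\ge2^{3k/2}$. If $\ell=0$ or $j=0$, then $\omega_P(L)=1$, and $\mu_P(L)$ is at most $(6m_1/m)^j$ or $(n'/u)^\ell$, respectively. So (P2) holds in these cases.

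If $j,\ell\ge1$, then, given $X'$, at most one book in the family covers a given pair. Hence
\[\mu_P(L)\le\Big(\frac{6m_1}m\Big)^j\cdot\frac{tu}{\xi mm_1}\cdot\frac{Q^{2/3}}u\Big(\frac{n'}u\Big)^{\ell-1}=\frac{6tQ^{2/3}}{\xi m^2}\Big(\frac{6m_1}m\Big)^{j-1}\Big(\frac{n'}u\Big)^{\ell-1}.\]
Since $\omega_P(L)=2^{j\ell}\le2^\ell\,2^{k(j-1)}$, it follows from~\eqref{eq:gain} that
\[\omega_P(L)\mu_P(L)\le\frac{12tQ^{2/3}}{\xi m^2}\Big(\frac nm\Big)^{j+\ell-2}\le\frac B{m^2}\Big(\frac nm\Big)^{j+\ell-2}.\]
This is (P3), and it implies (P2) because $B\le An$. So $\mu$ is a plan.
\end{proof}

\section{Proof of Lemma~\ref{lem:key}}\label{sec:key}

Let $c$ be a colouring and $\chi$ a complete colouring of $W$, and let $J\subset W$ and $F\subset\binom J2$. The \emph{resampling} $c'$ is the random colouring of $J$ that agrees with $c$ outside $F$, and that gives each $e\in F$ the value $\chi(e)$ with probability $p$ and the value $0$ otherwise, independently. We first show that resampling changes little, and then that the resampling robustly contains many patterns from a plan.

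\subsection{The resampling lemma}

\begin{lem}\label{lem:resample}
Let $0<\gamma<1$, $z\ge4$ and $\Lambda=\log(r+1)$, and let $|W|=m\ge4\Lambda^2\gamma^{-4}z$. Let $J$ be a uniformly random $z$-subset of $W$, and let $F$ be any random subset of $\binom J2$. Suppose that $\Gnp(W,p)$ has a colouring in $\cB$ with probability at least $\exp(-\gamma^2m^2/4)$. Then there is a random pair $(c,\chi)$, independent of $(J,F)$, with $c\in\cB$ and $\chi$ complete, such that the following hold.
\begin{enumerate}[\normalfont(i)]
\item There is a random colouring $\tilde c$ of $J$ such that $(J,F,\tilde c)$ has the same law as $(J,F,c')$, the colourings $\tilde c$ and $c|_J$ agree outside $F$, and they differ on at most $3\gamma\binom z2$ pairs in expectation.
\item For each $i\in[r]$, we have $\EE\max_{Z,Z'}\big|e_i^c(Z,Z')-p\,e_i^\chi(Z,Z')\big|^4\le4\gamma m^8$.
\end{enumerate}
\end{lem}

\begin{proof}
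Let $\Gamma$ be $\Gnp(W,p)$ conditioned on having a colouring in $\cB$, and let $c\in\cB$ be such a colouring, chosen as a function of $\Gamma$. For a set $T$ and a pair $e$, let $h(T,e)$ be the conditional entropy of $c(e)$ given the values of $c$ on all other pairs inside $T\cup e$. It lies in $[0,\Lambda]$, and is non-increasing in $T$.

Let $T_j$ be a union of $j$ independent uniformly random $z$-subsets of $W$, and set $h_j=\EE\,h(T_j,e)$, where $e$ is an independent uniformly random pair. There is some $j<\lceil\Lambda/\gamma^2\rceil$ with $h_j-h_{j+1}\le\gamma^2$. Let $T=T_j$, independent of $c$ and $(J,F)$, and note that
\begin{equation}\label{eq:Tsmall}
|T|\le2\Lambda z/\gamma^2\le\gamma^2m/(2\Lambda).
\end{equation}

Call a pair \emph{open} if it is disjoint from $T$. For open $e$, let $\theta_e$ be the conditional law of $c(e)$ given $T$ and the values of $c$ on the other pairs inside $T\cup e$, all of which meet $T$. Let $\kappa_e$ be $\theta_e$ conditioned on being non-zero. If $\theta_e(0)=1$, or if $e$ is not open, let $\kappa_e$ be uniform on $[r]$. Given $(T,c)$, choose $\chi(e)\sim\kappa_e$ independently for all $e$. Finally, let $\theta'_e=(1-p)\delta_0+p\,\kappa_e$.

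\begin{claim}\label{claim:error}
For each open $e\subset J$, let $E_e$ be a set of pairs, determined by $(T,J,F)$, with
\[\tbinom{T\cup e}2\setminus\{e\}\subset E_e\subset\tbinom{T\cup J}2\setminus\{e\}.\]
Let $\pi_e$ be the conditional law of $c(e)$ given $(T,J,F)$ and $c|_{E_e}$. Set $\err(e)=\dtv(\pi_e,\theta'_e)$ if $e$ is open, and $\err(e)=1$ otherwise. Then $\EE\,\err(e)\le3\gamma$, where $e$ is a uniformly random pair in $J$.
\end{claim}

\begin{proof}
The pair $e$ is uniform in $\binom W2$ and independent of $T$. By~\eqref{eq:Tsmall}, it fails to be open with probability at most $2|T|/m\le\gamma$. We will show that $\dtv(\pi_e,\theta_e)$ and $\dtv(\theta_e,\theta'_e)$, taken to be $0$ when $e$ is not open, each have expectation at most $\gamma$.

For open $e$, Pinsker's inequality gives
\[2\,\EE\big[\dtv(\pi_e,\theta_e)^2\mid T,J,F,e\big]\le h(T,e)-h(T\cup J,e),\]
and the right-hand side is non-negative for every $e$. Given $e$, the set $J\setminus e$ is a uniform $(z-2)$-subset of $W\setminus e$, so it can be coupled to lie inside a uniform $z$-subset of $W$. Hence $\EE\,h(T\cup J,e)\ge h_{j+1}$, and the right-hand side has expectation at most $\gamma^2$. This gives the first bound.

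For the second, note that $\dtv(\theta_e,\theta'_e)=|1-\theta_e(0)-p|$. Fix $T$, and let $c_T$ be the restriction of $c$ to the pairs meeting $T$. By~\eqref{eq:Tsmall}, its entropy is at most $|T|m\Lambda\le\gamma^2m^2/2$. The relative entropy of $\Gamma$ with respect to $\Gnp(W,p)$ is at most $\gamma^2m^2/4$. Conditioning on $c_T$ increases this, on average, by the mutual information of $\Gamma$ and $c_T$, and so to at most $3\gamma^2m^2/4$. Relative entropy with respect to a product measure is superadditive, so Pinsker's inequality gives
\[\sum_e\EE\big(\PP(e\in\Gamma\mid c_T)-p\big)^2\le\frac{3\gamma^2m^2}8\le\gamma^2\binom m2.\]
For open $e$, the variable $1-\theta_e(0)$ is a conditional expectation of $\PP(e\in\Gamma\mid c_T)$. The second bound follows by Jensen's inequality.
\end{proof}

To prove (i), reveal $T$, $J$, $F$, and the values of $c$ on all pairs inside $T\cup J$ except the open pairs of $F$. This determines $\theta'_e$ for every $e\subset J$. Set $\tilde c=c$ outside $F$, and for the pairs $e\in F$ that are not open, draw $\tilde c(e)\sim\theta'_e$ independently. Now reveal $c$ on the open pairs of $F$, one at a time in a fixed order. At each step, use fresh randomness to couple $c(e)$ optimally with a value $\tilde c(e)$ whose law, given the past, is $\theta'_e$.

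Given the initial information, the values of $\tilde c$ on $F$ are independent with laws $\theta'_e$, exactly as those of $c'$ are. The law of $c(e)$ given the past is of the form $\pi_e$, so Claim~\ref{claim:error} bounds the expected number of disagreements by $3\gamma\binom z2$.

To prove (ii), let $\Delta(u,v)=\mathbf 1[c(uv)=i]-p\,\mathbf 1[\chi(uv)=i]$ for $u\ne v$, and $\Delta(u,u)=0$. By two applications of the Cauchy--Schwarz inequality, the maximum in (ii) is at most $m^8$ times the average of
\[\Delta(v_1,v_2)\,\Delta(v_2,v_3)\,\Delta(v_3,v_4)\,\Delta(v_4,v_1)\]
over $W^4$. Tuples with a repeated vertex contribute at most $6/m\le\gamma$ to this average.

For the other tuples, take $v_1,\dots,v_4$ to be random distinct vertices of $J$, and let $e=v_1v_2$. Suppose that $e$ is open. Condition on $T$, $J$, $F$, the four vertices, the values of $c$ on all other pairs inside $T\cup J$, and the values of $\chi$ on the other three pairs of the cycle. None of the laws $\kappa_{e'}$ depends on $c(e)$, so the conditional expectation of $\Delta(v_1,v_2)$ is $\pi_e(i)-\theta'_e(i)$, where $E_e$ is as large as possible. The other three factors are determined, and have absolute value at most $1$. By Claim~\ref{claim:error}, the product has expectation at most $3\gamma$, and (ii) follows.
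\end{proof}

\subsection{Realising a plan}

We now adopt the notation of Lemma~\ref{lem:key}. Set $n_1=\lfloor2^{14}k^2n\rfloor$, let $(X,Y)$ be a uniformly random pair of disjoint $n_1$-subsets of $W$, and let $J=X\cup Y$. In type I, let $F$ be the set of pairs of $J$ that meet $X$. In type II, let $F$ be the set of pairs between $X$ and $Y$.

Call a colouring of $J$ \emph{rich} if more than $n_1/(2^9k^2A)$ vertex-disjoint members of $\cT$ appear in it. Call it \emph{robustly rich} if it remains rich after any changes to at most $n_1^2/(2^8k^2B)$ pairs of $F$.

\begin{lem}\label{lem:second}
Fix $c$ and $\chi$, and suppose that some $(n,A,B)$-plan $\mu$ for $(c,\chi)$ is supported on splittings of members of $\cT$. Then $c'$ is robustly rich with probability at least $3/4$.
\end{lem}

\begin{proof}
For $P$ in the support of $\mu$, let $\mathcal E_P$ be the event that $S(P)\subset X$, $K(P)\subset Y$, and $P$ appears in $c'$. Given the first two conditions, the pairs of $V(P)$ in $F$ are exactly the free pairs. By (P1), the third condition then has probability $1/\omega_P(V(P))$.

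Write $\sigma=n_1/m$. Given disjoint sets of sizes $j$ and $\ell$ with $j+\ell\le2k$, the probability that they lie in $X$ and $Y$ respectively is $(1\pm2^{-11})\sigma^{j+\ell}$. The events $\mathcal E_P$ and $\mathcal E_{P'}$ are disjoint unless $P$ and $P'$ agree on $L=V(P)\cap V(P')$ and split it in the same way, and in that case
\[\frac{\PP(\mathcal E_P\cap\mathcal E_{P'})}{\PP(\mathcal E_P)\PP(\mathcal E_{P'})}\le1.01\,\sigma^{-|L|}\omega_P(L).\]
So, for every $L_0\subset V(P)$,
\begin{equation}\label{eq:overlap}
\sum_{P':\,L_0\subset V(P')}\mu(P')\frac{\PP(\mathcal E_P\cap\mathcal E_{P'})}{\PP(\mathcal E_P)\PP(\mathcal E_{P'})}\le1.01\sum_{L_0\subset L\subset V(P)}\sigma^{-|L|}\omega_P(L)\mu_P(L).
\end{equation}
Note that $(1+n/n_1)^k\le1.01$ and $kA/n_1\le2^{-13}$. By (P2), the right-hand side of~\eqref{eq:overlap} is at most $2A/n_1$ if $L_0$ is a single vertex, and at most $1.02$ if $L_0=\emptyset$. By (P3), it is at most $2B/n_1^2$ if $L_0$ is a free pair.

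Give $P$ the random weight $\mu(P)\mathbf 1[\mathcal E_P]/\PP(\mathcal E_P)$. Let $\nu$ be the total weight, let $\nu(v)$ be the weight of the patterns containing $v$, and let $\nu(e)$ be the weight of those in which $e$ is a free pair. Then $\EE\nu=1$, and the bounds above give
\[\EE\nu^2\le1.02,\qquad\EE\sum_v\nu(v)^2\le\frac{2kA}{n_1},\qquad\EE\sum_e\nu(e)^2\le\frac{k^2B}{n_1^2}.\]
By Chebyshev's and Markov's inequalities, with probability at least $1-0.08-1/8\ge3/4$ we have
\[\nu>\frac12,\qquad\sum_v\nu(v)^2\le\frac{32kA}{n_1},\qquad\sum_e\nu(e)^2\le\frac{16k^2B}{n_1^2}.\]

Suppose that these hold, and change $c'$ on at most $n_1^2/(2^8k^2B)$ pairs of $F$. By the Cauchy--Schwarz inequality, the patterns affected have weight at most $1/4$. Likewise, the patterns that meet any given set of at most $n_1/(2^9kA)$ vertices have weight at most $1/4$. So a maximal family of disjoint members of $\cT$ appearing in the new colouring covers more than $n_1/(2^9kA)$ vertices, and the new colouring is rich.
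\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Suppose that the probability exceeds $\exp(-m^2/B^{11})$. We apply Lemma~\ref{lem:resample} to the pair $(J,F)$ just defined, with $\gamma=B^{-5}$ and $z=2n_1\le Dn$. Its hypotheses hold because $\gamma^2/4\ge B^{-11}$ and $4\Lambda^2D\le B^2$.

By part (ii) and Markov's inequality, $\chi$ fails to be a $B$-model of $c$ with probability at most $4r\gamma B^4\le4/D$. By condition (b) and Lemma~\ref{lem:second}, the colouring $c'$ is therefore robustly rich with probability at least $0.7$. By part (i), the same is true of $\tilde c$. Moreover, $\tilde c$ and $c|_J$ differ on more than $n_1^2/(2^8k^2B)$ pairs with probability at most $6\cdot2^8k^2B\gamma<0.1$. So $c|_J$ is rich with probability at least $1/2$. Since $J$ is independent of $c$, this remains true for some fixed $c\in\cB$.

For this $c$, choose $J$ conditioned on $c|_J$ being rich. Take a family of disjoint patterns witnessing this, and let $P$ be a uniformly random member of it. A non-empty set $L$ lies in at most one member of the family, so
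\[\PP\big(L\subset V(P)\big)\le2\Big(\frac{2n_1}m\Big)^{|L|}\frac{2^9k^2A}{n_1}\le\frac{DA}m\Big(\frac{Dn}m\Big)^{|L|-1}.\]
The law of $P$ is thus $(Dn,DA)$-spread on $W$, contradicting condition (a).
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:book}}\label{app:book}

The argument in this appendix is that of Balister et al.~\cite[Section 4]{Book}, with different parameters. For a complete colouring $\chi$, let $p_i(X,Y)=\min_{x\in X}d_i^\chi(x,Y)/|Y|$.

\begin{lem}[{\cite[Lemma 2.2]{Book}}]\label{lem:cited}
Let $X,Y_1,\dots,Y_r$ be non-empty sets of vertices of an $r$-coloured complete graph, and let $\alpha_1,\dots,\alpha_r>0$. There exist $x\in X$, $\ell\in[r]$, $\lambda\ge-1$, $X'\subset X$ and sets $Y_i'\subset Y_i$, with $Y_i'$ joined to $x$ in colour $i$, such that
\[|X'|\ge3^{-4r}\exp\big(-4r^{3/2}\sqrt{\lambda+1}\big)|X|,\qquad p_\ell(X',Y'_\ell)\ge p_\ell(X,Y_\ell)+\lambda\alpha_\ell,\]
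and, for every $i\in[r]$,
\[|Y_i'|=p_i(X,Y_i)|Y_i|,\qquad p_i(X',Y_i')\ge p_i(X,Y_i)-\alpha_i.\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:book}]
Take disjoint copies $Y_1,\dots,Y_r$ of $Y$. Extend $\chi$ so that $x\in X$ is joined in colour $i$ to $y\in Y_i$ exactly when $y\in N_i(x)$. Set $q=1/r-6\xi$ and $\lambda_0=\xi^{-3/2}$, and write $g_i=p_i(X,Y_i)-q$ for the current sets, so that initially $g_i\ge\xi$.

Start with $S_1=\dots=S_r=\emptyset$. Until some $S_i$ has $t$ elements, apply Lemma~\ref{lem:cited} with $\alpha_i=g_i/t$, and take one of the following steps.
\begin{itemize}
\item If $\lambda\le\lambda_0$, let $j$ be the most common colour between $x$ and $X'$. Add $x$ to $S_j$, replace $X$ by the neighbourhood of $x$ of colour $j$ in $X'$, and replace $Y_j$ by $Y_j'$. This \emph{colour step} multiplies $g_j$ by at least $1-1/t$.
\item If $\lambda>\lambda_0$, replace $X$ by $X'$ and $Y_\ell$ by $Y'_\ell$. This \emph{boost} multiplies $g_\ell$ by at least $1+\lambda/t$.
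\end{itemize}
No other $g_i$ decreases. Throughout, the pairs inside $S_i$, and those from $S_i$ to $X\cup Y_i$, have colour $i$.

There are at most $t$ colour steps in each colour, so $\xi/4\le g_i\le1$ at all times. It follows that every boost has $\lambda\le4t/\xi$, and that the sum of $\log(1+\lambda/t)$ over all boosts is at most $r\log(4/\xi)$. For $\lambda_0\le\lambda\le4t/\xi$ and $t$ large, we have $\log(1+\lambda/t)\ge\sqrt{\lambda\lambda_0}/(2t)$, as one sees by treating $\lambda\le t$ and $\lambda>t$ separately. Therefore
\[\sum_{\text{boosts}}\sqrt{\lambda\lambda_0}\le2rt\log(4/\xi).\]
Since $\xi$ is small, there are at most $\xi t$ boosts, and their values of $\sqrt\lambda$ sum to at most $t$.

As long as $|X'|\ge2$, each step shrinks $X$ by a factor of at most $\exp\big(O_r(1+\sqrt{\lambda+1})\big)$, for a total of $\exp\big(O_r(\xi^{-3/4}t)\big)$. If $C_1$ is large enough, then $|X'|\ge2$ throughout, and the process ends with $|S_i|=t$ for some $i$. The set $Y_i$ has been replaced at most $(1+\xi)t$ times, each time keeping a proportion at least $q$ of its elements. Its final size is thus at least $q^{(1+\xi)t}|Y|\ge e^{-C_1\xi t}r^{-t}|Y|$, as required.
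\end{proof}

\begin{thebibliography}{99}
\footnotesize

\bibitem{ACFK} B. Andrades, M. Campos, R. Filipe and A. Kats. Off-diagonal induced Ramsey numbers. arXiv:2611.06886, 2026.

\bibitem{ACDFM} L. Arag\~ao, M. Campos, G. Dahia, R. Filipe and J. P. Marciano. An exponential upper bound for induced Ramsey numbers. arXiv:2509.22629, 2025.

\bibitem{Book} P. Balister, B. Bollob\'as, M. Campos, S. Griffiths, E. Hurley, R. Morris, J. Sahasrabudhe and M. Tiba. Upper bounds for multicolour Ramsey numbers. \emph{J. Amer. Math. Soc.}, 39:765--780, 2026. Numbering as in arXiv:2410.17197.

\bibitem{CGMS} M. Campos, S. Griffiths, R. Morris and J. Sahasrabudhe. An exponential improvement for diagonal Ramsey. \emph{Ann. of Math.}, 203:869--932, 2026.

\bibitem{CDLRS} D. Conlon, D. Dellamonica Jr., S. La Fleur, V. R\"odl and M. Schacht. A note on induced Ramsey numbers. arXiv:1601.01493, 2016.

\bibitem{CFS} D. Conlon, J. Fox and B. Sudakov. On two problems in graph Ramsey theory. \emph{Combinatorica}, 32:513--535, 2012.

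\bibitem{CFZ} D. Conlon, J. Fox and Y. Zhao. Extremal results in sparse pseudorandom graphs. \emph{Adv. Math.}, 256:206--290, 2014.

\bibitem{CG} D. Conlon and W. T. Gowers. Combinatorial theorems in sparse random sets. \emph{Ann. of Math.}, 184:367--454, 2016.

\bibitem{Deu} W. Deuber. A generalization of Ramsey's theorem. In \emph{Infinite and Finite Sets}. North-Holland, 1975.

\bibitem{DS} N. Dragani\'c and B. Sudakov. Ramsey numbers of sparse graphs: the power of many cliques. arXiv:2612.02430, 2026.

\bibitem{Erd47} P. Erd\H{o}s. Some remarks on the theory of graphs. \emph{Bull. Amer. Math. Soc.}, 53:292--294, 1947.

\bibitem{EHP} P. Erd\H{o}s, A. Hajnal and L. P\'osa. Strong embeddings of graphs into colored graphs. In \emph{Infinite and Finite Sets}. North-Holland, 1975.

\bibitem{ES} P. Erd\H{o}s and G. Szekeres. A combinatorial problem in geometry. \emph{Compos. Math.}, 2:463--470, 1935.

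\bibitem{GNNW} P. Gupta, N. Ndiaye, S. Norin and L. Wei. Optimizing the CGMS upper bound on Ramsey numbers. arXiv:2407.19026, 2024.

\bibitem{KPR} Y. Kohayakawa, H. J. Pr\"omel and V. R\"odl. Induced Ramsey numbers. \emph{Combinatorica}, 18:373--404, 1998.

\bibitem{KS} G. Kozma and W. Samotij. Lower tails via relative entropy. \emph{Ann. Probab.}, 51:665--698, 2023.

\bibitem{Mar} K. Marton. Bounding $\bar d$-distance by informational divergence: a method to prove measure concentration. \emph{Ann. Probab.}, 24:857--866, 1996.

\bibitem{Mon} A. Montanari. Estimating random variables from random sparse observations. \emph{Eur. Trans. Telecommun.}, 19:385--403, 2008.

\bibitem{Nen} R. Nenadov. Erd\H{o}s--Szekeres bound for induced Ramsey numbers. arXiv:2611.36811, 2026.

\bibitem{RT} P. Raghavendra and N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{Proc. SODA}, 2012.

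\bibitem{Rod} V. R\"odl. The dimension of a graph and generalized Ramsey theorems. Master's thesis, Charles University, 1973.

\bibitem{Yang} T. Yang. Hypergraph containers with deferred constraints. arXiv:2611.39808, 2026.

\bibitem{ZKM} C. Zhong, M. Kashima and Y. Mao. A solution to the Kohayakawa--Pr\"omel--R\"odl conjecture. arXiv:2610.27478, 2026.

\end{thebibliography}

\end{document}
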